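# Root-n inference for smooth functionals of high-dimensional regressions: minimal sparsity and the efficiency bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Most estimands in causal inference are built from several regression functions. The average treatment effect has two, and it is root-$n$ estimable when either has sparsity below $\sqrt n/\log p$. We find the corresponding necessary and sufficient condition for every functional $\mathbb E F(\eta_1(X),\dots,\eta_d(X))$ with $F$ smooth. The function $F$ defines a graph on the regressions. When $p\ge n^{1+\alpha}$, root-$n$ estimation is possible if and only if the regressions of sparsity $O(\sqrt n/\log p)$ form a vertex cover of this graph. The other regressions may be arbitrary. A single estimator attains the optimal rate without knowing the cover and without any condition on the covariates. Below the threshold it gives Wald intervals, and it is efficient whenever the remaining regressions can be estimated consistently. Given lasso-type pilot estimates, it runs in polynomial time. The same method gives the minimal sparsity condition for time-varying treatments over any fixed number of periods. Finally, for binary data and superpolynomial $p$, we compute the exact local asymptotic minimax bound at the threshold. It is the classical efficiency bound plus an explicit curvature term.

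## 1 Introduction

We study inference on a scalar $\tau$ that depends on several unknown regressions on a covariate $X\in\mathbb R^p$, with $p$ much larger than the sample size. The basic example is the mean potential outcome $\tau=\mathbb E[r(X)]$, which we call the average treatment effect (ATE). It involves the outcome regression $r(x)=\mathbb E[Y\mid X=x,T=1]$ and the propensity score $\pi(x)=\mathbb P(T=1\mid X=x)$.

Suppose these are generalized linear models (GLMs) of sparsities $s_r$ and $s_\pi$. Double machine learning is root-$n$ consistent when $s_\pi s_r\ll n/\log^2p$ (Chernozhukov et al., 2018). Liu, Wang and Wang (2023), hereafter LWW, showed that much less is needed, namely
$$s_\pi\wedge s_r\ll \sqrt n/\log p,\qquad\text{with the other regression arbitrary.}\tag{1}$$

Many estimands involve more than two regressions, or depend on them nonlinearly. Examples are mediation effects, front-door effects, measures of effect heterogeneity and effects of time-varying treatments. This raises the following question.

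**Problem.** *Given a functional of several regressions, which of them must be sparse, and how sparse, for root-$n$ estimation to be possible? What is the efficiency bound under that minimal condition?*

### 1.1 Earlier work and contributions

For the ATE, Athey, Imbens and Wager (2018) treat a sparse outcome regression, and Wang and Shah (2024) treat a sparse propensity score. LWW obtain both guarantees with one estimator. Lower bounds at the scale $\sqrt n/\log p$ appear in Cai and Guo (2017), Bradic et al. (2019) and Wang and Shah (2024). Tan (2020) and Smucler, Rotnitzky and Robins (2019) allow one wrong working model, provided its limit is sparse. Gu et al. (2026) and Gu (2026) improve on the product rate for general function classes, in the partially linear model and, in the former paper, for linear functionals of a regression. LWW leave open the efficiency bound under (1), a tractable version of their nonconvex program, and extensions such as mediation.

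For more complex functionals, it is well understood which working models must be correct for consistency. See Tchetgen Tchetgen and Shpitser (2012), Molina et al. (2017), Luedtke et al. (2017), Rotnitzky, Robins and Babino (2017), Fulcher et al. (2020) and Qi and Zhang (2026). Root-$n$ inference in high dimensions has required more. For time-varying treatments, Bradic, Ji and Zhang (2024) need all models to be correct. Viviano and Bradic (2021) need all outcome regressions to be linear. Zhang, Ji and Bradic (2021) need only one correct model per period, but every working model must have a sparse limit. Kennedy (2022, §5.2) lists minimax rates for further functionals, and for non-Hölder classes, as open problems.

We prove four results.

1. **The minimal sparsity condition for every smooth functional** (Theorem 6). The minimax rate is $n^{-1/2}+s_*\log p/n$, where $s_*$ is the largest value of $s_j\wedge s_k$ over the edges of an explicit graph. Condition (1) is the case of one edge.
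2. **One estimator for all these functionals** (Theorem 3, Corollary 4 and Lemma 5). It adapts to the sparsity pattern, and it is efficient if the unrestricted regressions are estimated consistently at any rate. One version needs no design condition. Another runs in polynomial time, given pilot estimates of the kind LWW assume.
3. **The exact efficiency bound under minimal sparsity** (Theorem 7). For the ATE this answers the first open question of LWW, for binary outcomes and superpolynomial $p$.
4. **The minimal sparsity condition for time-varying treatments** (Theorem 8).

| Paper | Estimand | Must be sparse | Unrestricted |
|---|---|---|---|
| LWW | ATE | $\pi$ or $r$ | the other |
| Viviano and Bradic (2021) | $K$ periods | every $r_k$ | every $\pi_k$ |
| Zhang, Ji and Bradic (2021) | two periods | all four working limits | none of the limits |
| Theorem 6 | any smooth $F$ | any vertex cover | all others |
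| Theorem 8 | $K$ periods | $\pi_k$ or $r_k$, for each $k$ | all others |

*Table 1. Conditions for root-$n$ inference.*

The construction combines known ideas. Calibrating the gradient of an estimating function is due to Vermeulen and Vansteelandt (2015) and Tan (2020). Forecasting so that no weighted test can gain is defensive forecasting (Vovk, Takemura and Shafer, 2005; Chernov et al., 2010). Related tests appear in multicalibration (Gupta et al., 2022; Kim et al., 2022). The weight update is that of Cesa-Bianchi, Mansour and Stoltz (2007), and the averaging of sequential forecasts follows Yang and Barron (1999). The lower bounds use sparse mixtures, as in Ingster, Tsybakov and Verzelen (2010).

### 1.2 Notation and organization

We observe $N=3n$ independent copies of $O\sim P$, with $n\ge2$. They are split into samples $\mathcal D_{\rm tr}$, $\mathcal D_{\rm aux}$ and $\mathcal D$ of size $n$. The symbol $Pf$ integrates a fresh observation, holding $f$ fixed. For functions, $\|\cdot\|$ and $\|\cdot\|_1$ are the $L_2(P)$ and $L_1(P)$ norms. Constants $c,C>0$ may change between lines. They never depend on $n$, $p$, the sparsities or $P$.

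Section 2 defines the estimator and Section 3 analyzes it. Section 4 gives applications and extensions, and Section 5 concludes. Proofs are in the Appendix.

## 2 Smooth functionals: the sequentially calibrated estimator

Let $O=(X,Z)$, with $Z=(Z_1,\dots,Z_d)$ and $d$ fixed. Each $Z_j$ is regressed on $X$ within a stratum $\{R_j=1\}$.

**Condition 1.** Each $R_j$ is one of $1$, $Z_i$ or $R_i-Z_i$, where $i<j$ and $Z_i$ is binary. Also $0\le Z_j\le R_j$.

Thus $R_j=R_j(Z)$ is a known affine function of $Z$. The nuisance functions and the target are
$$\eta_j(x)=\mathbb E[Z_j\mid X=x,R_j=1],\qquad \tau=\mathbb E F(\eta(X)).$$
For the ATE, take $Z=(T,TY)$, $R=(1,T)$, $\eta=(\pi,r)$ and $F=r$. Any finite collection of categorical treatments and mediators, followed by a bounded outcome, can be coded in this way.

**Condition 2.** $\eta(X)\in\mathcal U=[c_0,1-c_0]^d$ for a known $c_0\in(0,1/2)$. The function $F$ is nonconstant and $C^3$ on $\mathcal U$.

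**Condition 3.** The known links $\phi_j:\mathbb R\to\mathbb R$ are $C^2$, satisfy $\phi_j'>0$, and have ranges containing $[c_0,1-c_0]$.

We call $\eta_j$ *$s$-sparse* if $\eta_j(X)=\phi_j(\beta^\top\tilde X)$, where $\tilde X=(1,X)$ and at most $s$ slopes are nonzero. For $\mathbf s\in\{1,2,\dots,\infty\}^d$, let $\mathcal M(\mathbf s)$ consist of the laws satisfying Conditions 1 and 2 under which each $\eta_j$ is $s_j$-sparse. The value $s_j=\infty$ means that $\eta_j$ is any measurable function. The law of $X$ and the sizes of the coefficients are unrestricted.

### 2.1 Preliminary: the curvature graph

For $u\in\mathcal U$, define recursively $\rho_j(u)=R_j(q(u))$ and $q_j(u)=u_j\rho_j(u)$. Each $\rho_j$ is a product of factors $u_i$ or $1-u_i$ with distinct $i<j$. We have $\mathbb E[Z\mid X]=q(\eta(X))$. Put
$$\psi(z,u)=F(u)+\sum_j\partial_jF(u)\frac{z_j-u_jR_j(z)}{\rho_j(u)},\qquad b(u,v)=\psi(q(v),u)-F(v).$$
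The nonparametric efficient influence function of $\tau$ is $\psi(Z,\eta(X))-\tau$. The number $b(u,v)$ is the conditional bias from using $u$ when the truth is $v$. Define
$$M_{jk}=\partial_j\partial_kF-\partial_jF\,\partial_k\log\rho_j-\partial_kF\,\partial_j\log\rho_k.\tag{2}$$

The *curvature graph* has vertices $1,\dots,d$. It has an edge $\{j,k\}$ whenever $M_{jk}$ is not identically zero on $\mathcal U$, with loops allowed. A *vertex cover* is a set of vertices that meets every edge. For the ATE, $M_{12}=-1/\pi$ and the diagonal vanishes, so the graph is a single edge.

**Lemma 1.** *Uniformly on $\mathcal U$, $b(u,v)=-\frac12(v-u)^\top M(u)(v-u)+O(|v-u|^3)$. If $S$ is a vertex cover and $u_S=v_S$, then $b(u,v)=0$.*

The quantity that governs the problem is
$$s_*=\max_{\{j,k\}\text{ an edge}}s_j\wedge s_k,\tag{3}$$
with $s_*=0$ if there are no edges. It is the least $s$ for which $\{j:s_j\le s\}$ is a vertex cover.

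### 2.2 Sequential calibration

A *fit* is a measurable map $u:\mathbb R^p\to\mathcal U$. For any fit and any vertex cover $S$, Lemma 1 and Taylor's theorem give
$$P\psi(\cdot,u)-\tau=-\sum_{j\in S}P\{\partial_j\psi(\cdot,u)(\eta_j-u_j)\}+O\Big(\sum_{j\in S}\|\eta_j-u_j\|^2\Big),\tag{4}$$
where $\partial_j=\partial/\partial u_j$. We therefore attach two *residuals* to coordinate $j$:
$$\partial_j\psi(z,u)\qquad\text{and}\qquad\zeta_j(z,u)=z_j-u_jR_j(z).$$
Making the first nearly orthogonal to $\eta_j-u_j$ controls the linear term of (4). Doing so for the second controls the quadratic term. We test both properties for all $j$ at once, so $S$ need not be known.

From $\mathcal D_{\rm tr}$, form for each $j$ a finite *dictionary* of functions of $x$, bounded by a constant. Its elements are *anchors* $f$, which are guesses of $\eta_j$, and *directions* $g$, along which a guess may be wrong. There is at least one anchor. Each element has a code length $\ell\ge1$, and $\sum e^{-\ell}\le1$ over the dictionary. Section 3.2 gives two concrete dictionaries.

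For each $j$, each of its two residuals $\xi$, and each element of its dictionary, form the *bets*
$$\pm\lambda\,\xi(z,u)\{f(x)-u_j\}\qquad\text{or}\qquad\pm\lambda\,\xi(z,u)g(x).$$
Here $\lambda>0$ is a sufficiently small constant. List the bets as $B_i(x,z,u)$, with code lengths $\ell_i$.

Start from probability weights $w_i^1\propto e^{-\ell_i}$, and pass through the observations $(X_t,Z_t)$ of $\mathcal D_{\rm aux}$. At step $t$, choose a fit $u^t$ such that
$$\max_{v\in\mathcal U}\ \sum_iw_i^tB_i\big(x,q(v),u^t(x)\big)\le 1/n\qquad\text{for all }x.\tag{5}$$
Then set $w_i^{t+1}\propto w_i^t\{1+B_i(X_t,Z_t,u^t(X_t))\}$. Inequality (5) says that the weighted bet has almost no expected gain, whatever $\eta$ is. It can always be met.

**Lemma 2.** *There is a grid of $O(n^d)$ points in $\mathcal U$ that contains a solution of (5) for every $x$ and every weight vector. It suffices to check (5) at the corners $v$ of $\mathcal U$.*

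Let $u^t(x)$ be the first such grid point. The estimator is
$$\hat\psi(x,z)=\frac1n\sum_{t=1}^n\psi(z,u^t(x)),\qquad \hat\tau=\frac1n\sum_{O\in\mathcal D}\hat\psi(O).$$
Let $\bar\tau$ be the average of $\hat\tau$ over the three cyclic rotations of the samples. With $D$ dictionary elements, the computation takes $O(n^2(D+n^d))$ arithmetic operations and function evaluations.

## 3 Smooth functionals: theoretical analysis

Conditions 1–3 are assumed throughout this section.

### 3.1 Bias, normality and efficiency

We measure how well the $j$th dictionary describes $\eta_j$ by
$$\Gamma_j=\inf\Big\{\|\eta_j-f\|^2+\frac{\ell(f)}n+\sum_g|c_g|\Big(\|g\|^2+\frac{\ell(g)}n\Big)+\Big\|\eta_j-f-\sum_gc_gg\Big\|_1\Big\}.$$
The infimum is over anchors $f$ and real coefficients $c_g$ of the directions.

By (5), the total wealth of the bets stays bounded in mean. So no single bet can gain much more than its code length, on the logarithmic scale, over the whole pass. This makes both terms of (4) small on average over $t$.

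**Theorem 3.** *For every law $P$ and every vertex cover $S$,*
$$\mathbb E\big[\,|P\hat\psi-\tau|\ \big|\ \mathcal D_{\rm tr}\big]\le C\sum_{j\in S}\Gamma_j,\qquad \mathbb E\big[\,\|\hat\psi-\psi(\cdot,\eta)\|^2\ \big|\ \mathcal D_{\rm tr}\big]\le C\sum_{j=1}^d\Gamma_j .$$

Regressions outside $S$ do not enter the bias bound.

**Corollary 4.** *Along any sequence of laws, suppose $\sum_{j\in S}\Gamma_j=o_P(n^{-1/2})$ for some vertex cover $S$.*

*(i) We have $\sqrt n(\hat\tau-\tau)=n^{-1/2}\sum_{O\in\mathcal D}\{\hat\psi(O)-P\hat\psi\}+o_P(1)$. If $\operatorname{Var}_P\hat\psi\ge c$ with probability tending to one, then $\sqrt n(\hat\tau-\tau)/\hat V^{1/2}\Rightarrow\mathcal N(0,1)$, where $\hat V$ is the sample variance of $\hat\psi$ on $\mathcal D$.*

*(ii) If also $\Gamma_j=o_P(1)$ for all $j$, then $\sqrt N(\bar\tau-\tau)=N^{-1/2}\sum_{i\le N}\{\psi(Z_i,\eta(X_i))-\tau\}+o_P(1)$.*

For the ATE, the variance condition holds if $\operatorname{Var}(Y\mid X,T=1)\ge c$. The condition in (ii) holds once any bounded $L_2$-consistent estimate of $\eta_j$ is added as an anchor, at the cost of a constant in the code lengths. LWW conjectured this efficiency property for their own estimator.

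### 3.2 The minimal sparsity condition

*The exhaustive dictionary.* Draw $\vartheta_1,\dots,\vartheta_n$ uniformly from $[c_0,1-c_0]$. For a set $J$ of covariates, consider the GLMs with link $\phi_j$, support in $J$ and rational coefficients, clipped to $[c_0,1-c_0]$. Keep the first one, in a fixed enumeration, for each distinct pattern $(1\{\vartheta_i<f(X_i)\})_{i\le n}$ on $\mathcal D_{\rm tr}$. Call this set $\mathcal N_{j,J}$. The anchors are the members of all the $\mathcal N_{j,J}$, with $\ell=(|J|+2)\log(4pn)$. There are no directions.

*The linearized dictionary.* Suppose $\|X\|_\infty\le1$ and $L:=\log(2p+2)\le n$. Let $\hat\beta$ be a pilot estimate from $\mathcal D_{\rm tr}$. Let $\bar\phi_j$ be a compactly supported $C^2$ function equal to $\phi_j$ on $\phi_j^{-1}[c_0,1-c_0]$. Use the single anchor $\bar\phi_j(\hat\beta^\top\tilde x)$, with $\ell=1$. Use the $p+1$ directions $\sqrt{L/n}\,\bar\phi_j'(\hat\beta^\top\tilde x)\tilde x_l$, each with $\ell=L$.

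**Lemma 5.** *Both dictionaries satisfy $\sum e^{-\ell}\le 1$. Suppose $\eta_j$ is $s$-sparse with coefficient $\beta$, where $s\ge1$.*

*(i) For the exhaustive dictionary, $\mathbb E\Gamma_j\le Cs\log(pn)/n$.*

*(ii) For the linearized dictionary, $\Gamma_j\le C\big\{n^{-1}+P[\{\tilde X^\top(\hat\beta-\beta)\}^2]+\|\hat\beta-\beta\|_1\sqrt{L/n}\big\}$.*

Under the usual lasso rates, the bound in (ii) is $O_P(sL/n)$. So if the pilots attain those rates on a vertex cover, we obtain error $O_P(n^{-1/2}+s_*L/n)$ in polynomial time. The other pilots may be arbitrary.

Let $\mathcal R_n(\mathbf s)=\inf_{\tilde\tau}\sup_{P\in\mathcal M(\mathbf s)}\mathbb E|\tilde\tau-\tau|$, the infimum being over all estimators.

**Theorem 6.** *(i) With the exhaustive dictionaries, for all $n$, $p$ and $\mathbf s$,*
$$\sup_{P\in\mathcal M(\mathbf s)}\mathbb E|\hat\tau-\tau|\le C\Big\{\frac1{\sqrt n}+\min\Big(1,\frac{s_*\log(pn)}n\Big)\Big\}.$$

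*(ii) We have $\mathcal R_n(\mathbf s)\ge c/\sqrt n$. For every integer $1\le s\le s_*\wedge p$, we also have*
$$\mathcal R_n(\mathbf s)\ge c\min\Big(1,\frac{s\log(1+p/s^2)}n\Big).$$
*These bounds persist if $X$ must be centered and sub-Gaussian, with entries in $[-1,1]$ and covariance eigenvalues in $[1/2,2]$.*

*(iii) Fix $\alpha>0$. If $p\ge n^{1+\alpha}$, then*
$$\mathcal R_n(\mathbf s)=O(n^{-1/2})\quad\Longleftrightarrow\quad s_*=O(\sqrt n/\log p).$$
*If $p\ge n^{2+\alpha}$, then $\mathcal R_n(\mathbf s)\asymp n^{-1/2}+\min(1,s_*\log p/n)$ for all $\mathbf s$.*

In the last regime, an edge with two unrestricted endpoints rules out uniform consistency. For the ATE this is the phenomenon of Robins and Ritov (1997).

### 3.3 The efficiency bound under minimal sparsity

At the threshold, the bias and the standard error have the same order. We now find the exact risk there.

**Condition 4.** All $Z_j$ are binary, and the functions $R_1,\dots,R_d$ are distinct.

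Then $Z$ records a path in a binary tree. Its law $Q_u$ given $\eta(X)=u$ is an affine function of $q(u)$, with Fisher information $\mathcal I(u)=\operatorname{diag}[\rho_j(u)/\{u_j(1-u_j)\}]$.

Let $X^0$ consist of a fixed number of the covariates. Fix any law $P^0$ of $(X^0,Z)$ whose regressions $\eta^0(X^0)$ stay in a compact subset of the interior of $\mathcal U$. Put $\psi_0=\psi(Z,\eta^0(X^0))$, and let $V=\operatorname{Var}_{P^0}\psi_0$ be the classical efficiency bound. Define
$$\Lambda_\pm=\max_{u}\ \max\big\{0,\ \lambda_{\max}\big(\pm\mathcal I^{-1/2}M\mathcal I^{-1/2}(u)\big)\big\},$$
where $u$ ranges over the support of $\eta^0(X^0)$.

The local model $\mathcal L_N(\delta)$ consists of the laws with three properties:

- the law of $X^0$ has density in $[1-\delta,1+\delta]$ with respect to its law under $P^0$;
- $|\eta(X)-\eta^0(X^0)|_\infty\le\delta$;
- the regressions in some vertex cover are GLMs in a common set of $s$ covariates.

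The conditional law of the other covariates is unrestricted.

**Theorem 7.** *Assume Condition 4. Let $s\to\infty$, $\log N=o(\log p)$ and $s\log p/\sqrt N\to\kappa\in[0,\infty)$. Then*
$$\lim_{\delta\downarrow0}\ \lim_{N\to\infty}\ \inf_{\tilde\tau}\sup_{P\in\mathcal L_N(\delta)}N\,\mathbb E(\tilde\tau-\tau)^2=V+\kappa^2\Big(\frac{\Lambda_++\Lambda_-}2\Big)^2,$$
*where the inner limit may be read as either $\liminf$ or $\limsup$.*

For the ATE with a binary outcome, the third property is exactly $s_\pi\wedge s_r\le s$. Writing $\pi,r$ for the regressions under $P^0$, the bound is
$$\operatorname{Var}(r)+\mathbb E\frac{r(1-r)}{\pi}+\kappa^2\operatorname*{ess\,sup}\frac{(1-\pi)\,r(1-r)}{\pi^2}.$$
Hence the classical bound is the right one if and only if $s\log p=o(\sqrt N)$. The extra term depends on the worst overlap, whereas the classical term depends on its average.

## 4 Applications and extensions

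### 4.1 Mediation and other causal functionals

Formula (2) reduces the minimal sparsity condition to differentiation. Let $A$ be a binary mediator. Write $m_t=\mathbb P(A=1\mid X,T=t)$, $r_t=\mathbb E[Y\mid X,T=t]$ and $r_{ta}=\mathbb E[Y\mid X,T=t,A=a]$. Let all mediator regressions have sparsity $s_m$, and all outcome regressions sparsity $s_r$.

| Estimand | $F$ | Types of edges | $s_*$ |
|---|---|---|---|
| Mediation formula | $m_0r_{11}+(1-m_0)r_{10}$ | $\pi m,\ \pi r,\ mr$ | median of $s_\pi,s_m,s_r$ |
| Front-door formula | $m_1\bar r_1+(1-m_1)\bar r_0$, where $\bar r_a=\pi r_{1a}+(1-\pi)r_{0a}$ | $\pi m,\ mr$ | $s_m\wedge(s_\pi\vee s_r)$ |
| Effect heterogeneity | $(r_1-r_0)^2$ | $\pi r$, $rr$ with loops | $s_r$ |
| Incremental effect (Kennedy, 2019), odds multiplier $\theta\ne1$ | $\dfrac{\theta\pi r_1+(1-\pi)r_0}{\theta\pi+1-\pi}$ | $\pi r$, loop at $\pi$ | $s_\pi$ |

*Table 2. The effective sparsity of four estimands.*

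For example, the mediation formula is root-$n$ estimable exactly when two of its three groups of regressions have sparsity $O(\sqrt n/\log p)$. The analyst need not know which two.

### 4.2 Time-varying treatments

Let $O=(X_1,T_1,\dots,X_K,T_K,Y)$, with $K$ fixed, $X_k\in\mathbb R^p$, binary $T_k$ and $Y\in[0,1]$. Put $H_k=(X_1,\dots,X_k)$ and $I_k=T_1\cdots T_{k-1}$. Define
$$\pi_k=\mathbb P(T_k=1\mid H_k,I_k=1),\qquad r_{K+1}=Y,\qquad r_k=\mathbb E[r_{k+1}\mid H_k,I_{k+1}=1].$$
Assume $\pi_k,r_k\in[c_0,1-c_0]$ for $k\le K$. Under sequential ignorability, $\tau=\mathbb Er_1$ is the mean outcome under sustained treatment (Robins, 1986). Let $\pi_k$ and $r_k$ be GLMs in $H_k$, with links as in Condition 3 and sparsities $s_{\pi,k},s_{r,k}\in\{1,\dots,\infty\}$. The evolution of the covariates is otherwise unrestricted.

Take $\eta=(1/\pi_1,r_1,\dots,1/\pi_K,r_K)$. A fit $u=(a_1,m_1,\dots,a_K,m_K)$ now has $(a_k,m_k)$ a function of $H_k$, with values in
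$$\mathcal U_k=[1,1/c_0]\times[-\bar m_k,\bar m_k],\qquad\bar m_k=(1+2/c_0)^{K-k}.$$
The usual doubly robust estimating function is $\psi=Y_1$, where
$$Y_{K+1}=Y,\qquad Y_k=m_k+T_ka_k(Y_{k+1}-m_k).$$
Put $W_k=\prod_{l<k}T_la_l$. Both coordinates of period $k$ use the two residuals
$$\partial\psi/\partial m_k=W_k(1-T_ka_k),\qquad \partial\psi/\partial a_k=W_kT_k(Y_{k+1}-m_k).$$
Norms for period $k$ carry the factor $I_k$, as in $\|f\|^2=P(I_kf^2)$.

The weighted sum of the bets of period $k$ has the form
$$W_k\{\Phi_1(1-T_ka_k)+\Phi_2T_k(Y_{k+1}-m_k)\}.$$
Here $\Phi=(\Phi_1,\Phi_2)$ is a known function of $(H_k,a_k,m_k)$, affine in $(a_k,m_k)$. In place of (5), choose $(a_k,m_k)$ on a grid so that
$$\max_{y\in\mathcal U_k}\Phi^\top\{y-(a_k,m_k)\}\le c_0^K/(Kn).\tag{6}$$
The rest of the procedure is unchanged.

**Theorem 8.** *In this model, (6) always has a solution on a grid of $O(n^2)$ points. Theorem 3, Corollary 4, Lemma 5 and Theorem 6(i), (iii) hold, as do the two lower bounds in Theorem 6(ii). The graph consists of the $K$ disjoint edges $\{\pi_k,r_k\}$, so*
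$$s_*=\max_{k\le K}\ s_{\pi,k}\wedge s_{r,k}.$$

One estimator thus gives root-$n$ inference under all $2^K$ patterns, with $K$ of the $2K$ regressions arbitrary.

### 4.3 General function classes

Theorem 3 does not use the GLM structure. For a class $\mathcal F_j$ of possible values of $\eta_j$, let $\mathsf H_j(\varepsilon)$ be one plus the logarithm of its covering number in the supremum norm.

**Corollary 9.** *Let $\delta_j\in(0,1]$ satisfy $\int_0^{\delta_j}\sqrt{\mathsf H_j(\varepsilon)}\,d\varepsilon\le\sqrt n\,\delta_j^2$. There is a dictionary with $\Gamma_j\le C\delta_j^2$ whenever $\eta_j\in\mathcal F_j$. Hence, in Section 2 or Section 4.2,*
$$\mathbb E|\hat\tau-\tau|\le C\Big(n^{-1/2}+\sum_{j\in S}\delta_j^2\Big)$$
*for every vertex cover $S$ whose classes are correctly specified.*

The familiar requirement $\delta_j=o(n^{-1/4})$ is therefore needed only on a vertex cover.

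## 5 Concluding remarks

The minimal sparsity condition for a smooth functional depends only on which entries of its curvature matrix vanish. At the threshold, the extreme eigenvalues of the normalized matrix determine the loss of efficiency.

Several questions remain. The exhaustive dictionary has exponential size, and we do not know whether polynomial time is possible without design conditions. Our characterization requires $p\ge n^{1+\alpha}$. The constant in Theorem 7 may differ when $p$ grows polynomially or the design is restricted, and the estimator attaining it uses the center $P^0$. Outcomes are assumed bounded, and we have not studied finite-sample performance.

## Appendix A. Proofs for Section 2

### A.1 Proof of Lemma 1

The map $q$ sends $\mathcal U$ onto the convex polytope
$$\mathcal K=\{z:c_0R_j(z)\le z_j\le(1-c_0)R_j(z)\text{ for all }j\}.$$
Its inverse $u_j=z_j/R_j(z)$ is smooth. Put $G=F\circ q^{-1}$. The derivative of $z_j/R_j(z)$ at $q(u)$, in the direction $z-q(u)$, is $\{z_j-u_jR_j(z)\}/\rho_j(u)$. Hence
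$$\psi(z,u)=G(q(u))+\nabla G(q(u))^\top\{z-q(u)\}.\tag{7}$$
So $v\mapsto b(u,v)$ vanishes with its gradient at $v=u$. Its Hessian there is $-Dq^\top\nabla^2G\,Dq$. On the other hand,
$$b(u,v)=F(u)-F(v)+\sum_j\partial_jF(u)(v_j-u_j)\rho_j(v)/\rho_j(u),$$
whose Hessian at $v=u$ is $-M(u)$. Thus $M=Dq^\top\nabla^2G\,Dq$, and the expansion follows.

Now let $u_S=v_S$. Put $z_t=(1-t)q(u)+tq(v)$ and $y_t=q^{-1}(z_t)$. For $j\in S$, the affine function $z_j-u_jR_j(z)$ vanishes at both ends of the segment. So the $S$-coordinates of $y_t$ are constant. Since $M$ vanishes on $S^c\times S^c$,
$$\frac{d^2}{dt^2}G(z_t)=\dot y_t^\top M(y_t)\dot y_t=0.$$
Therefore $G$ equals its tangent along the segment, and (7) gives $b(u,v)=0$. ∎

### A.2 Proof of Lemma 2

Both residuals are affine in $z$ and vanish at $z=q(u)$. For $\partial_j\psi$ this follows by differentiating (7). For fixed $x$, the weighted bet is therefore $\Phi(u)^\top\{z-q(u)\}$. The map $\Phi$ is bounded and Lipschitz, uniformly in $x$ and the weights.

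By Brouwer's theorem, the map $z\mapsto\operatorname{Proj}_{\mathcal K}\{z+\Phi(q^{-1}(z))\}$ has a fixed point $q(u)$. The characterization of projections gives $\Phi(u)^\top\{z-q(u)\}\le0$ for all $z\in\mathcal K$. The nearest point of a grid of mesh $c/n$ then satisfies (5). Finally, $q(v)$ is affine in each coordinate of $v$ separately, so the maximum in (5) is attained at a corner. ∎

## Appendix B. Proofs for Section 3

### B.1 Proof of Theorem 3

Condition on $\mathcal D_{\rm tr}$, and write $\Delta_j=\eta_j-u_j$. The residuals are bounded by a constant $C_0$, and the second derivatives of $\psi$ in $u$ are bounded. Beyond this we use only three properties, valid for every vertex cover $S$.

- **(P1)** $P\psi(\cdot,u)=\tau$ for every fit with $u_S=\eta_S$.
- **(P2)** $P\{\zeta_j(\cdot,u)\Delta_j\}\ge c_1\|\Delta_j\|^2-C\sum_{l\in S,\,l>j}\|\Delta_l\|^2$ for every fit and every $j\in S$.
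- **(P3)** $\sum_iw_i^tPB_i(\cdot,u^t)\le1/n$.

Property (P1) is Lemma 1. Property (P2) holds because its left side equals $P\{\rho_j(\eta)\Delta_j^2\}$. Property (P3) is (5) at $v=\eta(x)$. Take $\lambda\le c_1/(8C_0^2)$, small enough that $|B_i|\le1/2$.

*Step 1: no bet has a large cumulative mean.* Let $\bar w_i=e^{-\ell_i}/(4d)$, so that $\sum_i\bar w_i\le1$. Put
$$E_i=\prod_{t\le n}\{1+B_i(O_t,u^t)\},\qquad \mu_i=\sum_{t\le n}P(B_i-2B_i^2)(\cdot,u^t).$$
By (P3), the $\bar w$-weighted sum of the partial products grows in conditional mean by a factor of at most $1+1/n$ per step. Hence $\mathbb E\sum_i\bar w_iE_i\le e$.

For $|y|\le1/2$ we have $(1+y)^{-1}\le1-y+2y^2$. Successive conditioning then gives $\mathbb E[e^{\mu_i}/E_i]\le1$. By Cauchy–Schwarz, $\mathcal E=\sum_i\bar w_ie^{\mu_i/2}$ has mean at most $\sqrt e$.

Let $\Xi=1+\log(4d)+\log_+\mathcal E$. Then $\mathbb E\Xi\le C$, and $\mu_i\le2\Xi\ell_i$ for all $i$.

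For a sequence of functions $g^t$, write
$$\langle\xi,g\rangle=\frac1n\sum_tP\{\xi(\cdot,u^t)g^t\},\qquad[g]^2=\frac1n\sum_t\|g^t\|^2.$$
Using both signs of each bet, we obtain
$$|\langle\xi,g\rangle|\le2\lambda C_0^2[g]^2+\frac{2\Xi\ell}{\lambda n}.\tag{8}$$
This holds for every direction $g$, and for $g^t=f-u_j^t$ with $f$ any anchor. Here $\ell$ is the corresponding code length.

*Step 2: the fits are accurate on $S$.* Decompose
$$\Delta_j^t=(f-u_j^t)+\sum_gc_gg+\Big(\eta_j-f-\sum_gc_gg\Big).$$
Apply (8) to the first two parts and boundedness of $\xi$ to the third. Since $[f-u_j]^2\le2[\Delta_j]^2+2\|\eta_j-f\|^2$, both residuals of coordinate $j$ satisfy
$$|\langle\xi,\Delta_j\rangle|\le\tfrac12c_1[\Delta_j]^2+C\Xi\Gamma_j.\tag{9}$$
Take $\xi=\zeta_j$ and average (P2) over $t$. For $j\in S$ this gives
$$[\Delta_j]^2\le C\Xi\Gamma_j+C\sum_{l\in S,\,l>j}[\Delta_l]^2.$$
Downward induction on $j$ yields
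$$\sum_{j\in S}[\Delta_j]^2\le C\Xi\sum_{j\in S}\Gamma_j.\tag{10}$$

*Step 3: conclusion.* Apply (P1) to the fit $(\eta_S,u^t_{S^c})$ and expand around $u^t$. This gives (4) for $u^t$. Average over $t$, and use (9) with $\xi=\partial_j\psi$ together with (10). We find $|P\hat\psi-\tau|\le C\Xi\sum_{j\in S}\Gamma_j$.

By Jensen's inequality, $\|\hat\psi-\psi(\cdot,\eta)\|^2\le C\sum_j[\Delta_j]^2$. Apply (10) with $S=\{1,\dots,d\}$. Taking expectations proves both bounds. ∎

### B.2 Proof of Corollary 4

Theorem 3 and the conditional Markov inequality give $P\hat\psi-\tau=o_P(n^{-1/2})$. This is the representation in (i). Given the first two samples, its summands are i.i.d. and uniformly bounded. The Berry–Esseen theorem applies, and $\hat V-\operatorname{Var}_P\hat\psi=O_P(n^{-1/2})$. This proves (i).

For (ii), replace $\hat\psi$ by $\psi(\cdot,\eta)$ in the centered sum. The change has conditional mean zero and conditional variance at most $\|\hat\psi-\psi(\cdot,\eta)\|^2=o_P(1)$. Now average over the three rotations. ∎

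### B.3 Proof of Lemma 5

(i) Let $|J|=s$. The sets $\{(x,\vartheta):\vartheta<f(x)\}$ are half-spaces in the variables $(x_J,\phi_j^{-1}(\vartheta))$. Their VC dimension is at most $s+2$. By Sauer's lemma, $|\mathcal N_{j,J}|\le(n+1)^{s+2}$. Hence $\sum e^{-\ell}\le\sum_{s\ge0}2^{-s-2}<1$.

Suppose $J$ contains the support of $\eta_j$. Almost surely no $\vartheta_i$ equals $\eta_j(X_i)$, so a rational coefficient vector has the same pattern as $\eta_j$. Let $f\in\mathcal N_{j,J}$ represent this pattern. The classifiers defined by $f$ and $\eta_j$ agree on the sample. They disagree on a fresh point with probability $\|f-\eta_j\|_1/(1-2c_0)$.

For a class with shatter coefficients $\mathsf S$, the probability that some member agrees with the truth on $n$ points but has error above $y$ is at most $2\mathsf S(2n)2^{-ny/2}$ (Devroye, Györfi and Lugosi, 1996, Theorem 12.7). Integrating this tail gives
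$$\Big(\mathbb E\min_{f\in\mathcal N_{j,J}}\|f-\eta_j\|_1^2\Big)^{1/2}\le\frac{Cs\log n}n.\tag{11}$$
Since $\|f-\eta_j\|^2\le\|f-\eta_j\|_1$, part (i) follows.

(ii) Here $\sum e^{-\ell}=e^{-1}+1/2<1$. Take $c_l=\sqrt{n/L}\,(\beta_l-\hat\beta_l)$. Each direction has $\|g\|^2+\ell/n\le CL/n$. Both the squared error of the anchor and the Taylor remainder are at most $C\{\tilde x^\top(\hat\beta-\beta)\}^2$ pointwise. Substitute into the definition of $\Gamma_j$. ∎

### B.4 Proof of Theorem 6

(i) We have $|\hat\tau|\le C$ and $\mathbb E|\hat\tau-P\hat\psi|\le Cn^{-1/2}$. If $s_*<\infty$, apply Theorem 3 and Lemma 5(i) with $S=\{j:s_j\le s_*\}$.

(ii) Let $Q_u$ be the law of $Z$ generated by $Z_j=R_j\cdot\operatorname{Bernoulli}(u_j)$, with independent coins. Its support is a fixed finite set, on which its mass function is smooth in $u$ and bounded below. Let $\nu$ be uniform on $\{\pm1\}^p$.

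There is an interior point where $\nabla F\ne0$. Two constant functions $\eta$ near that point, separated by $c/\sqrt n$ along the gradient, give the bound $c/\sqrt n$ by Le Cam's two-point method.

*The hypotheses.* Take an edge $\{j,k\}$ with $s_j\wedge s_k\ge s$. There are an interior point $u^0$ and a vector $w$ supported on $\{j,k\}$ with $w^\top M(u^0)w\ne0$. Put $\theta_l=\phi_l^{-1}(u_l^0)$ and
$$u_l(y)=\phi_l\big(\theta_l+yw_l/\phi_l'(\theta_l)\big).$$
Then $u'(0)=w$, and $u(y)\in\mathcal U$ for $|y|\le y_0$, where $y_0>0$ is a constant.

For $|J|=s$, let $U_J=s^{-1/2}\sum_{l\in J}X_l$. Let $0<a\le a_0$, with $a_0$ a small constant. Under $P_J$, draw $X$ from $\nu$ conditioned on $|aU_J|\le y_0$, and then draw $Z$ from $Q_{u(aU_J)}$. Thus $P_J\in\mathcal M(\mathbf s)$.

Since $\nu U_J^4\le3$, the excluded event has probability $O(a^4)$. The law of $X$ is symmetric and has $\nu$-density at most $1+O(a^4)$. Together with $\nu(v^\top X)^4\le3|v|^4$, this gives the stated design properties.

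Under $P_0$, let $X\sim\nu$, and let $Z$ be independent of $X$ with its marginal law under $P_J$. That marginal does not depend on $J$, and its mean $\bar q$ lies in $\mathcal K$. The regressions of $P_0$ equal the constant $q^{-1}(\bar q)\in\mathcal U$. So $P_0\in\mathcal M(\mathbf s)$.

*Separation.* Under $P_J$, the variable $U_J$ has mean $0$, variance $1+O(a^2)$ and bounded fourth moment. Also
$$q(u(aU_J))-\bar q=aU_J\,Dq(u^0)w+O\{a^2(1+U_J^2)\}.$$
Expanding $G$ around $\bar q$ gives
$$\tau(P_J)-\tau(P_0)=P_J\,G\big(q(u(aU_J))\big)-G(\bar q)=\tfrac12a^2w^\top M(u^0)w+O(a^3).$$
This does not depend on $J$ and has absolute value at least $ca^2$.

*Closeness.* Let $L_J=dP_J/dP_0$. Off the excluded event, $|L_J-1|\le Ca(1+|U_J|)$. Hence $P_0(L_J-1)^2\le Ca^2$. The marginals of $Z$ agree, so $\mathbb E_0[L_J\mid Z]=1$. By symmetry in the coordinates of $J$,
$$L_J-1=\sum_{\emptyset\ne A\subset J}\gamma_{|A|}(Z)\prod_{l\in A}X_l,$$
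with coefficients that do not depend on $J$. If $|J\cap J'|=m$, then, as in Dembo, Kagan and Shepp (2001),
$$P_0(L_JL_{J'})-1=\sum_{i\ge1}\binom mi P_0\gamma_i^2\le\frac ms\sum_{i\ge1}\binom siP_0\gamma_i^2\le\frac{Ca^2m}s.$$

Draw $J$ and $J'$ independently and uniformly. Then $m$ is hypergeometric, and its moment generating function is at most that of $\operatorname{Bin}(s,s/p)$ (Hoeffding, 1963, Theorem 4). The divergence between the mixture of the $P_J^N$ and $P_0^N$ therefore satisfies
$$1+\chi^2\le\mathbb Ee^{CNa^2m/s}\le\exp\Big\{\frac{s^2}p\big(e^{CNa^2/s}-1\big)\Big\}.$$
Take $a^2=\min\{a_0^2,\ s\log(1+p/s^2)/(CN)\}$. Then $1+\chi^2\le e$, so the total variation distance is bounded away from one. Le Cam's method gives risk at least $ca^2$.

(iii) If $p\ge n^{1+\alpha}$, sufficiency follows from (i). For necessity, use (ii) with $s=s_*\wedge\lfloor\sqrt n\rfloor$, for which $\log(1+p/s^2)\ge c\log p$. This gives
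$$\sqrt n\,\mathcal R_n(\mathbf s)\ge c\min\{\sqrt n,\ \log p,\ s_*\log p/\sqrt n\}.$$
If $p\ge n^{2+\alpha}$, use $s=s_*\wedge n$ instead. ∎

### B.5 Proof of Theorem 7: the upper bound

Constants here may depend on $P^0$, but not on $\delta$. Let $\mathcal B(x)=\{u:|u-\eta^0(x^0)|_\infty\le2\delta\}$. As in Appendix A.1, $q(\mathcal B(x))$ is convex. For $u,v\in\mathcal B(x)$,
$$\mathrm{KL}(Q_v\|Q_u)=\tfrac12(v-u)^\top\mathcal I(\eta^0(x^0))(v-u)\{1+O(\delta)\}.$$
By Lemma 1, for each sign $\sigma$,
$$-\sigma b(u,v)\le\Lambda_\sigma'\,\mathrm{KL}(Q_v\|Q_u),\qquad\Lambda_\sigma'=\Lambda_\sigma+C\delta.\tag{12}$$

*Step 1: experts.* Build the sets $\mathcal N_{j,J}$ from $\lceil\delta N\rceil$ observations, and condition on them. An *expert* is a triple $\iota=(S,f,\sigma)$. Here $S$ is a vertex cover, $\sigma$ is a sign, and $f\in\prod_{j\in S}\mathcal N_{j,J}$ for some $|J|=s$. Clip $f$ to the sides of $\mathcal B(x)$. The logarithm $\ell$ of the number of experts satisfies
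$$\ell\le s\log p+Cs\log N=(1+o(1))s\log p.$$
For $P\in\mathcal L_N(\delta)$, let $\epsilon$ be the least value of $\sum_{j\in S}\|f_j-\eta_j\|_1$ over the experts. By (11), $N\mathbb E\epsilon^2\to0$ uniformly in $P$.

For $u\in\mathcal B(x)$, let $v_\iota(x,u)$ minimize
$$\Lambda'_\sigma\mathrm{KL}(Q_v\|Q_u)+\sigma b(u,v)\qquad\text{over }v\in\mathcal B(x)\text{ with }v_S=f(x).$$
In the coordinates $q(v)$, the domain is compact and convex and the divergence is strictly convex. By Lemma 1, $G$ is affine on the domain, and hence so is $b(u,\cdot)$. The minimizer is therefore unique and continuous in $u$.

The minimum is nonnegative by (12). By first-order optimality, the linearization of the objective at $v_\iota$ is also nonnegative on the domain. That is,
$$-\sigma b(u,v)\le\Lambda_\sigma'\,\mathbb E_{Z\sim Q_v}\log\frac{Q_{v_\iota(x,u)}(Z)}{Q_u(Z)}\qquad\text{if }v\in\mathcal B(x),\ v_S=f(x).\tag{13}$$

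*Step 2: forecasting.* Put $m=\lfloor(1-2\delta)N\rfloor$. Suppose we have $m$ observations from a law $P'$ whose regressions $\eta'(x)$ lie in $\mathcal B(x)$. Start with uniform weights on the experts. At step $t$, let $u^t(x)\in\mathcal B(x)$ be the lexicographically least solution of
$$Q_u=\sum_\iota w_\iota^tQ_{v_\iota(x,u)}.$$
A solution exists by Brouwer's theorem. Then multiply $w_\iota^t$ by the likelihood ratio in (13), evaluated at $(X_t,Z_t,u^t(X_t))$.

The weights still sum to one. So the cumulative log likelihood ratio of each expert is at most $\ell$. Each term is $O(\delta)$, so this sum differs from the sum of its conditional means by $O(\delta\sqrt m)$ in $L_2$.

Fix $(S,f)$, and let $\epsilon'$ be the $L_1(P')$ distance between $f$ and $\eta_S'$. Apply (13) at $v=(f,\eta'_{S^c})$ and integrate over $X$. Replacing this $v$ by $\eta'$ changes each side by $O(\delta\epsilon')$, because both sides have gradient $O(\delta)$ in $v$. Use both signs. Then $m^{-1}\sum_tP'b(u^t,\eta')$ lies in $[-\Lambda_+'\ell/m,\ \Lambda_-'\ell/m]$, up to an error of $L_2$ norm at most $C\delta(\epsilon'+m^{-1/2})$.

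Let $D(P')=\tau(P')-P'\psi_0$, and define
$$\hat D=\frac1m\sum_t\{\psi(Z_t,u^t(X_t))-\psi_0(O_t)\}+\frac{(\Lambda_+'-\Lambda_-')\ell}{2m}.$$
The summands are $O(\delta)$ and have conditional means $D(P')+P'b(u^t,\eta')$. Hence
$$\big[\mathbb E\{\hat D-D(P')\}^2\big]^{1/2}\le\frac{(\Lambda_+'+\Lambda_-')\ell}{2m}+C\delta(\epsilon'+m^{-1/2}).\tag{14}$$

*Step 3: removing the cross term.* Let $\check\tau=m^{-1}\sum_t\psi_0(O_t)+\hat D$. Its two parts may be correlated, so we use a Hunt–Stein type average. For $|h|\le H=\delta^{-1/2}$, let $dP_h\propto e^{h\psi_0/\sqrt m}dP$.

This tilt changes the regressions, and the relative density of $X$, by $O(H/\sqrt m)$. For large $N$, (14) thus applies to $P_h$ with $\epsilon'\le2\epsilon+CH/\sqrt m$. Its right side is at most $\beta/\sqrt m$, where
$$\beta=\frac{(\Lambda'_++\Lambda'_-)\ell}{2\sqrt m}+C\sqrt\delta+C\sqrt m\,\epsilon.$$
Since $D(P)=-Pb(\eta^0,\eta)$, we have $\sqrt m\,|D(P_h)-D(P)|\le C\delta H=C\sqrt\delta$. Also $\operatorname{Var}_{P_h}\psi_0=V+O(\delta)$ for large $N$. It follows that
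$$\sqrt m\{\tau(P_h)-\tau(P)\}=hV+O(\sqrt\delta).\tag{15}$$

In the exponential family $P_h^m$, the covariance of $m^{-1/2}\sum_t\psi_0(O_t)$ with $\sqrt m\hat D$ equals $\frac d{dh}\mathbb E_h[\sqrt m\hat D]$. Its average over $h\in[-H,H]$ is therefore at most $(2\beta+C\sqrt\delta)/(2H)$. Consequently,
$$\frac1{2H}\int_{-H}^Hm\,\mathbb E_h\{\check\tau-\tau(P_h)\}^2dh\le V+\beta^2+C\sqrt\delta(1+\beta).\tag{16}$$

The final estimator draws $h$ uniformly from $[-H,H]$. It keeps each unused observation with probability $\exp\{(h\psi_0-H\sup|\psi_0|)/\sqrt m\}$. The kept observations are i.i.d. from $P_h$. The estimator computes $\check\tau$ from the first $m$ of them and reports $\check\tau-hV/\sqrt m$. If fewer than $m$ are kept, which has exponentially small probability, it reports zero.

Combine (15) and (16), and average over the preliminary sample. Letting $N\to\infty$ and then $\delta\downarrow0$ gives the upper bound. ∎

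### B.6 Proof of Theorem 7: the lower bound

Fix $\varepsilon\in(0,1)$. Let $dP_h\propto e^{h\psi_0/\sqrt N}dP^0$, a law of $(X^0,Z)$ with regressions $\eta^h$. This family is locally asymptotically normal, and $\sqrt N\{\tau(P_h)-\tau(P^0)\}\to hV$.

We use the local asymptotic minimax theorem (van der Vaart, 1998, §8.7) in the following form. There are a finite set $\mathcal H$ and a level $t_0<\infty$ such that every sequence of randomized estimators satisfies
$$\liminf_N\max_{h\in\mathcal H}\mathbb E_h\min\big[N\{\tilde\tau-\tau(P_h)\}^2,\,t_0\big]\ge V-\varepsilon.\tag{17}$$
One takes $\mathcal H$ to be the support of a nearly least favorable finite prior in the Gaussian limit. We will hide two perturbations, one of each sign $\sigma$, behind each $P_h$.

*Step 1: directions.* Suppose $\kappa\Lambda_\sigma>0$. For a vector $v$, put $w_j(u)=v_j\phi_j'(\phi_j^{-1}(u_j))$. Choose $v\ne0$ so that $\sigma w^\top Mw=\Lambda_\sigma w^\top\mathcal Iw$ at a support point attaining $\Lambda_\sigma$. By continuity, there is a set $E_\sigma$ of values of $X^0$, of positive probability, on which
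$$\sigma w^\top Mw\ge(1-\varepsilon)\Lambda_\sigma\,w^\top\mathcal Iw.$$
Here $w$, $M$ and $\mathcal I$ are evaluated at $\eta^0(X^0)$. Define $a\to0$ by
$$\tfrac12a^2P^0(1_{E_\sigma}w^\top\mathcal Iw)=(1-\varepsilon)s\log p/N.$$
If $\kappa\Lambda_\sigma=0$, take $a=0$.

Let $\phi$ act coordinatewise. By the implicit function theorem, for large $N$ there is a function $\mu^{h,\sigma}(x^0)=\phi^{-1}(\eta^h(x^0))+O(a^2)$ such that
$$\tfrac12\sum_{y=\pm1}q\big(\phi(\mu^{h,\sigma}+a1_{E_\sigma}yv)\big)=q(\eta^h).\tag{18}$$

*Step 2: hypotheses.* Put $p'=\lfloor p/(4s)\rfloor$, so that $\log p'\sim\log p$. Let $L$ be uniform on $\{1,\dots,s-d\}$, and let $U_1,\dots,U_{p'}$ be random signs. These are independent of each other and of $X^0$. The covariates are:

- $X^0$;
- the coordinates of $\mu^{h,\sigma}(X^0)$, for all $h\in\mathcal H$ and both signs;
- the variables $1_{E_\sigma}(X^0)1\{L=k\}U_l$, for all $\sigma$, $k$ and $l$;
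- zeros in the remaining positions.

For $\omega\in\{1,\dots,p'\}^{s-d}$, define $P_{h,\sigma,\omega}$ by drawing $X^0$ as under $P_h$ and setting
$$\eta(X)=\phi\big(\mu^{h,\sigma}(X^0)+a1_{E_\sigma}(X^0)U_{\omega_L}v\big).$$
All $d$ regressions are GLMs in a common set of $s$ covariates. So this law lies in $\mathcal L_N(\delta)$ for large $N$. Its functional does not depend on $\omega$. By (18) and a second-order expansion of $G$,
$$\sigma\sqrt N\{\tau(P_{h,\sigma,\omega})-\tau(P_h)\}\to b_\sigma\ge(1-\varepsilon)^2\kappa\Lambda_\sigma,\tag{19}$$
where $b_\sigma$ does not depend on $h$.

*Step 3: the perturbations cannot be detected.* Let the statistician observe all of $(X^0,Z,L,U)$. Extend $P_h$ by making $(L,U)$ independent of $(X^0,Z)$. By (18) and Condition 4,
$$dP_{h,\sigma,\omega}/dP_h=1+\gamma(X^0,Z)U_{\omega_L},\qquad|\gamma|\le Ca.$$
There is nothing to prove if $a=0$. Otherwise, the definition of Fisher information gives $P_h\gamma^2/2=(1-\varepsilon+o(1))s\log p/N$.

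Condition on $(X_i^0,Z_i,L_i)_{i\le N}$, which has the same law under both measures. The sum $\frac12\sum_{i:L_i=k}\gamma_i^2$ has mean $(1-\varepsilon+o(1))\log p$ and variance $O(a^2\log p)$. By Chebyshev's inequality, it is at most $(1-\varepsilon/2)\log p$ for every $k$, except with probability $O(sa^2/\log p)=O(s^2/N)=o(1)$.

Draw $\omega$ uniformly. The conditional likelihood ratio of the mixture is a product of independent factors
$$\bar A_k=\frac1{p'}\sum_{l\le p'}A_{kl},\qquad A_{kl}=\prod_{i:L_i=k}(1+\gamma_iU_{il}).$$
For each $k$, the $A_{kl}$ are i.i.d. with mean one. Choose $\varrho\in(1,2]$ with $\varrho(1-\varepsilon/2)<1$. On the event above,
$$\mathbb EA_{kl}^\varrho\le\exp\Big\{(1+o(1))\frac{\varrho(\varrho-1)}2\sum_{i:L_i=k}\gamma_i^2\Big\}\le p^{\varrho(\varrho-1)(1-\varepsilon/2)+o(1)}.$$
Independent centered variables satisfy $\mathbb E|\sum_l Y_l|^\varrho\le2\sum_l\mathbb E|Y_l|^\varrho$ (von Bahr and Esseen, 1965). Hence
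$$\mathbb E|\bar A_k-1|^\varrho\le C(p')^{1-\varrho}\,\mathbb EA_{kl}^\varrho\le p^{-c},$$
where $c>0$ depends on $\varepsilon$. Total variation is subadditive over products. So the mixture is within $sp^{-c/\varrho}+o(1)=o(1)$ of $P_h^N$ in total variation, because $\log s=o(\log p)$.

*Step 4: conclusion.* Put $\bar b=(b_++b_-)/2$ and $Y=\sqrt N\{\tilde\tau-\tau(P_h)\}-(b_+-b_-)/2$. For $t_1\ge2(\bar b^2+t_0)$,
$$\tfrac12\sum_\sigma\min\{(Y-\sigma\bar b)^2,t_1\}\ge\bar b^2+\min(Y^2,t_0).$$
By (19) and Step 3, the maximal scaled risk is at least the $P_h^N$-expectation of the left side, less $o(1)$, for each $h\in\mathcal H$. Apply (17) to the shifted estimator. This gives the lower bound $V-\varepsilon+\bar b^2$. Let $\varepsilon\downarrow0$. ∎

## Appendix C. Proofs for Section 4

### C.1 Proof of Theorem 8

The argument of Lemma 2, applied to the rectangle $\mathcal U_k$, gives a solution of (6). When $I_k=0$, the residuals of period $k$ vanish and $\psi$ does not depend on $(a_k,m_k)$. So Appendix B.1 applies with the norms of Section 4.2, once (P1)–(P3) are checked. Take $\zeta=\partial\psi/\partial m_k$ for the coordinate $a_k$, and $\zeta=\partial\psi/\partial a_k$ for the coordinate $m_k$.

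*(P1).* Let $\tilde u=(\eta_S,u_{S^c})$, with corresponding variables $\tilde Y_k$. We claim that $\mathbb E[\tilde Y_k\mid H_k,I_k=1]=r_k$. If $k=K$, or if the claim holds at $k+1$, then
$$\mathbb E[\tilde Y_{k+1}\mid H_k,I_{k+1}=1]=r_k.\tag{20}$$
The conditional mean of $\tilde Y_k$ is then $\tilde m_k+\pi_k\tilde a_k(r_k-\tilde m_k)$. This equals $r_k$, because $\tilde a_k=1/\pi_k$ or $\tilde m_k=r_k$. The case $k=1$ gives (P1).

*(P2).* For $a_k$, the left side equals $P\{W_k\pi_k(1/\pi_k-a_k)^2\}$, and $W_k\ge I_k$. For $m_k$, by (20) it equals
$$P\{W_k\pi_k(r_k-m_k)^2\}+P\{W_kT_k(Y_{k+1}-\tilde Y_{k+1})(r_k-m_k)\}.$$
The $L_2$ norm of $I_{k+1}(Y_{k+1}-\tilde Y_{k+1})$ is at most $C\sum\|\Delta_l\|$, where the sum runs over coordinates $l\in S$ of later periods. Young's inequality gives (P2).

*(P3).* By downward induction, $|Y_{k+1}|\le\bar m_k$. Put $y_k=\mathbb E[Y_{k+1}\mid H_k,I_{k+1}=1]$, so that $(1/\pi_k,y_k)\in\mathcal U_k$. Given $H_k$ and $I_k=1$, the weighted bet of period $k$ has mean
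$$W_k\pi_k\,\Phi^\top\{(1/\pi_k,y_k)-(a_k,m_k)\}\le1/(Kn),$$
by (6) and $W_k\le c_0^{-K}$. Summing over $k$ gives (P3).

This proves Theorem 3 and Corollary 4 in the present model. Lemma 5 carries over with two changes. The patterns are multiplied by $I_k$. For the coordinate $a_k$ we use the reciprocals of the anchors for $\pi_k$ or, in the linearized dictionary, the link $1/\phi$. The upper bound in Theorem 6 follows.

For the lower bounds, let period $k$ attain $s_*$, and let $\phi$ be the link of $r_k$. Consider the ATE problem $(X,T,TY')$ with binary $Y'$, the propensity link of period $k$, and the outcome link $(\phi-c_0)/(1-2c_0)$. Embed it as follows:

- set $(X_k,T_k)=(X,T)$ and $Y=c_0+(1-2c_0)TY'$;
- if $k<K$, let the first coordinate of $X_{k+1}$ be $TY'$;
- let all other covariates be zero, and all other treatments be independent fair coins.

Then $\pi_k$ and $r_k$ have the required links and sparsities. The other propensity scores and the earlier $r_l$ are constant. Each later $r_l$ is a function of one binary covariate, and is therefore 1-sparse. The target is $c_0+(1-2c_0)\tau_{\rm ATE}$. So the bounds of Theorem 6(ii) transfer, and (iii) follows as before. ∎

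### C.2 Proof of Corollary 9

Drop the index $j$. Since $\mathsf H\ge1$, we have $\delta\ge n^{-1/2}$. Let $\varepsilon_i=2^{-i}\delta$, stopping at the first index $i_*$ with $\varepsilon_{i_*}\le\delta^2$. Take minimal $\varepsilon_i$-nets of $\mathcal F$, and put $\ell_i=\mathsf H(\varepsilon_i)+i$. Monotonicity gives $\varepsilon_i\sqrt{\mathsf H(\varepsilon_i)}\le\sqrt n\,\delta^2$. Hence $\ell_0\le n\delta^2$ and $\ell_i\le Cn$.

The anchors are the points of net $0$, with code length $\ell_0$. For each point $f$ of net $i\ge1$, let $f^-$ be a nearest point of net $i-1$. Include the direction $\sqrt{\ell_i/n}\,(f-f^-)/\varepsilon_i$, with code length $\ell_i$. These functions are bounded by a constant, and $\sum e^{-\ell}\le\sum_{i\ge0}e^{-1-i}<1$.

Start from the point of net $i_*$ nearest to $\eta$ and follow the map $f\mapsto f^-$. The chain ends at an anchor within $2\delta$ of $\eta$. Use the coefficients $\varepsilon_i\sqrt{n/\ell_i}$ along the chain. Then
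$$\Gamma\le C\delta^2+C\sum_{i\ge1}\varepsilon_i\sqrt{\ell_i/n}\le C\delta^2,$$
by comparison with the entropy integral. Theorem 3 completes the proof. ∎
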